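\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,a4}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem*{Thm2}{Theorem}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Coro}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Exem}[Thm]{Example}
\newtheorem{Nota}[Thm]{Notation}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}

\def\NN{{\mathbb N}}
\def\ZZ{{\mathbb Z}}
\def\RR{{\mathbb R}}
\def\QQ{{\mathbb Q}}
\def\CC{{\mathbb C}}
\newcommand{\mfA}{\mathfrak{A}}
\newcommand{\mfS}{\mathfrak{S}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\IET}{\operatorname{IET}}
\newcommand{\Rec}{\operatorname{Rec}}
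\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\Homeo}{\operatorname{Homeo}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\Hb}{H_{\mathrm b}}
\newcommand{\Cb}{C_{\mathrm b}}
\newcommand{\interfo}[2]{\mathopen{[}#1,#2\mathclose{[}}

\begin{document}

\title{Bounded cohomology of groups of interval exchanges}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let IET be the group of interval exchange transformations. We prove that its bounded cohomology vanishes in every positive degree, with coefficients in any unitary representation, and more generally in any isometric representation on a uniformly convex Banach space. The same holds for the groups $\IET(\Gamma)$ and $\IET^{\bowtie}(\Gamma)$ attached to a subgroup $\Gamma$ of $\RR/\ZZ$, for the groups of rectangle and polytope exchanges in every dimension, for the topological full group of every minimal almost finite groupoid, and for the derived subgroups of all these groups.

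The proof rests on the fact that the bounded cohomology of such a group is insensitive to modifications on sets of small measure. This fact does not require any amenability. We use it to show that the group of piecewise isometries of a Euclidean polytope is boundedly acyclic if and only if the dimension is at most $2$.
\end{abstract}

\maketitle

\section{Introduction}

An \textit{interval exchange} is a bijection of $\interfo{0}{1}$ obtained by cutting it into finitely many half-open intervals and translating them. These maps form a group $\IET$. If the intervals may also be reversed, and maps which agree off a finite set are identified, one gets the group $\IET^{\bowtie}$. Let $\Gamma$ be a subgroup of $\RR/\ZZ$, with preimage $\tilde\Gamma$ in $\RR$. Requiring the cut points to lie in $\tilde\Gamma$ defines subgroups $\IET(\Gamma)$ and $\IET^{\bowtie}(\Gamma)$. All groups are given the discrete topology, and $D(G)$ is the derived subgroup of $G$.

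\medskip

The homology of $\IET$ is now well understood. Its abelianization is given by the invariant of Sah and Arnoux--Fathi \cite{Arn}, which Lacourte refined as follows.

\begin{Thm2}[Lacourte \cite{Lac}]
Let $\Gamma$ be dense. There is a signature homomorphism $\eps_\Gamma$ which identifies the abelianization of $\IET(\Gamma)$ with the quotient of $\tilde\Gamma\otimes\tilde\Gamma$ by the relations $a\otimes b+b\otimes a=0$. The abelianization of $\IET^{\bowtie}(\Gamma)$ is an elementary abelian $2$-group.
\end{Thm2}

The higher homology of $\IET(\Gamma)$ was later described by means of infinite loop spaces; see Li \cite{Li}, Kupers--Lemann--Malkiewich--Miller--Sroka \cite{KLMMS} and the references there.

A second line of research asks how close $\IET$ is to being amenable. Katok asked whether it has a non-abelian free subgroup, and generic pairs do not generate one \cite{DFG,Gou}. Cornulier \cite{Cor} asked whether it is amenable. After the work of Juschenko--Monod \cite{JM}, it was proved in \cite{JMMS} that $\IET(\Gamma)$ is amenable when $\Gamma$ has rational rank at most $2$.

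Bounded cohomology lies between these two subjects. In degree $2$ it controls quasimorphisms, which are the coarse counterpart of the abelianization. Moreover a group is amenable if and only if its bounded cohomology vanishes in positive degrees for all dual Banach modules \cite{Joh}. For Thompson's group $F$, Monod \cite{Mon22} proved the vanishing for all separable dual modules. Campagnolo, Fournier-Facio, Lodha and Moraschini \cite{CFLM} extended this to many groups, among them the group of compactly supported interval exchanges of a half-line. These proofs move supports off themselves, again and again. This is impossible on $\interfo{0}{1}$, where a finite measure is preserved. For that case the closest result we know is the uniform perfectness of $\IET^{\bowtie}$, due to Guelman and Liousse \cite{GuL}, which implies that the quasimorphisms of this group are bounded.

\medskip

A group $G$ is \textit{boundedly acyclic} if $\Hb^n(G,\RR)=0$ for all $n\geq 1$. We call it \textit{UC-acyclic} if $\Hb^n(G,V)=0$ for all $n\geq 1$ and every linear isometric action of $G$ on a uniformly convex Banach space $V$. This includes the trivial module, all unitary representations, and all isometric representations on $L^p$-spaces with $1<p<\infty$. The main theorem is:

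\begin{Thm}\label{Thm IET}
For every subgroup $\Gamma$ of $\RR/\ZZ$, the groups $\IET(\Gamma)$ and $\IET^{\bowtie}(\Gamma)$ and their derived subgroups are UC-acyclic. In particular this holds for $\IET$ and $\IET^{\bowtie}$.
\end{Thm}

\begin{Coro}\label{Coro quasi}
Let $\Gamma$ be dense. Every quasimorphism on $\IET(\Gamma)$ is at bounded distance from a homomorphism which factors through $\eps_\Gamma$, and every quasimorphism on $\IET^{\bowtie}(\Gamma)$ is bounded. For both groups, the stable commutator length vanishes, and so does the $\ell^1$-seminorm of every real homology class of positive degree.
\end{Coro}

The argument does not use the order structure of the interval, and it applies much more widely.

\begin{Thm}\label{Thm general}
Let $G$ be one of the following groups. Then every subgroup of $G$ which contains $D(G)$ is UC-acyclic.
\begin{enumerate}
\item The topological full group of a minimal, essentially principal, almost finite \'etale groupoid over the Cantor set.
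\item The group $\Rec_d$ of rectangle exchanges of \cite{CL}, or the group of piecewise translations of a polytope of $\RR^d$ with polytopal pieces, for any $d\geq 1$.
\item The measurable full group of an ergodic measure-preserving automorphism of a standard non-atomic probability space.
\end{enumerate}
\end{Thm}

\begin{Rem}
Case (1) contains all free minimal Cantor actions of $\ZZ^d$ \cite[Lemma 6.3]{Mat}. For $d=2$ the full group can have non-abelian free subgroups \cite{EM}, so the vanishing is not explained by amenability of $G$. For a free Cantor action of an infinite amenable group, almost finiteness is equivalent to comparison \cite{KS}. With the comparison theorems of the recent preprints \cite{GlL,LMW}, case (1) therefore covers every free minimal Cantor action of a countable amenable group.
\end{Rem}

Without any amenability assumption, the method shows that the bounded cohomology of a full group is a measure-theoretic invariant.

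\begin{Thm}\label{Thm measurable}
Let a countable group $\Lambda$ act freely and minimally on the Cantor set, with a unique invariant probability measure and with comparison. Let $G$ be the topological full group and $\widehat G$ the measurable full group. Then the restriction $\Hb^n(\widehat G,\RR)\to\Hb^n(G,\RR)$ is an isomorphism for all $n$, and $\Hb^n(\Lambda,\RR)$ embeds in these spaces.
\end{Thm}

For a $d$-dimensional polytope $P$ of $\RR^d$, let $\Aut(P)$ be the scissors automorphism group of \cite{KLMMS}. It consists of the piecewise isometries of $P$ with finitely many polytopal pieces, up to null sets. For $P=[0,1]$ it is $\IET^{\bowtie}$. We obtain a dichotomy with the same critical dimension as the Banach--Tarski paradox.

\begin{Thm}\label{Thm scissors}
If $d\leq 2$ then $\Aut(P)$ is UC-acyclic. If $d\geq 3$ then $\Hb^3(\Aut(P),\RR)\neq 0$.
\end{Thm}

\begin{Rem}
Our class of coefficients is smaller than the class of separable dual modules treated in \cite{Mon22,CFLM}. We do not know whether Theorem \ref{Thm IET} extends to that class. Our results neither use nor decide the amenability of $\IET$.
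\end{Rem}

Let us describe the proof for $G=\IET$. The elements of small support do not form a subgroup. However, in the group $E$ of sequences in $G$, taken up to finitely many terms, the sequences whose supports have measure tending to $0$ form a normal subgroup $N$. In $N$ there is unlimited room to move supports. Monod's theorem then implies that $E$ and $E/N$ have the same bounded cohomology. Every bounded cocycle of $G$ extends to $E$, and so its class comes from $E/N$. Modulo $N$, a countable subgroup of $G$ lies in a product of finite alternating groups. On that product the extended cocycle is a coboundary, by averaging in each factor. A second application of Monod's theorem, inside the product of alternating groups, carries this vanishing to the quotient.

This argument is given for abstract groups in Section \ref{Section approximation}. Section \ref{Section full} turns it into a criterion for full groups, which we check for interval and polytope exchanges in Section \ref{Section IET}. Section \ref{Section nonamenable} treats the non-amenable case.

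Several ingredients come from earlier work. Displacement arguments in bounded cohomology go back to Matsumoto--Morita \cite{MM}. The quotient $E/N$ is a variant of the metric ultraproducts used for sofic groups \cite{ES}, and ultrapowers are combined with bounded cohomology, for another purpose, in \cite{GLMR}. Writing a single transformation as a periodic one times one of small support is a classical way to study commutators; see \cite{Fat,GuL}.

\section{Preliminaries}

We write $\mfS_h$ and $\mfA_h$ for the symmetric and alternating groups on $h$ letters.

\subsection{Bounded cohomology}~

\smallskip

A \textit{$G$-module} is a real Banach space $V$ with a linear isometric action of $G$. Let $\Cb^n(G,V)$ be the space of bounded $G$-equivariant maps $G^{n+1}\to V$, with the supremum norm and the differential
\[
dc(g_0,\ldots,g_{n+1})=\sum_{i=0}^{n+1}(-1)^i c(g_0,\ldots,\widehat{g_i},\ldots,g_{n+1}).
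\]
The cohomology of this complex is $\Hb^n(G,V)$. Replacing $G^{n+1}$ by $S^{n+1}$, where $S$ is any nonempty free $G$-set, gives the same cohomology. We refer to \cite{Mon01} for these basic facts.

If $G$ is finite and $c$ is a cocycle of degree $n\geq 1$, then
\begin{equation}\label{Eq average}
b(g_1,\ldots,g_n)=\frac{1}{|G|}\sum_{g\in G}c(g,g_1,\ldots,g_n)
\end{equation}
is an equivariant cochain with $db=c$ and $\|b\|\leq\|c\|$.

\subsection{Reflexive modules}~

\smallskip

Uniformly convex spaces are reflexive. We need two consequences of weak compactness.

\begin{Lem}\label{Lemma countable}
Let $V$ be a reflexive $G$-module and $c\in\Cb^n(G,V)$ a cocycle, with $n\geq 1$. If the restriction of $c$ to every countable subgroup is a coboundary, then $c$ is a coboundary.
\end{Lem}

\begin{proof}
For a countable subgroup $H$, let $\kappa(H)<\infty$ be the infimum of the norms of the primitives of $c|_H$. It increases with $H$. Any sequence of countable subgroups generates a countable subgroup, so $\kappa$ is bounded. Choose uniformly bounded primitives $b_H$. Choose an ultrafilter on the set of countable subgroups which contains $\{H\mid g\in H\}$ for every $g\in G$. The pointwise weak limit of the $b_H$ along it is a bounded equivariant primitive of $c$.
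\end{proof}

\begin{Lem}\label{Lemma splitting}
Let $N$ be a normal subgroup of a group $E$, and $W$ a reflexive $E$-module. Then $W=W^N\oplus W'$, where $W^N$ is the space of $N$-fixed vectors and $W'$ is a closed $E$-invariant subspace.
\end{Lem}

\begin{proof}
Let $W'$ be the closed span of the vectors $gw-w$ with $g\in N$ and $w\in W$. It is $E$-invariant since $N$ is normal. By the Ryll-Nardzewski theorem, a group of linear isometries which preserves a nonempty weakly compact convex set fixes a point of it. The closed convex hull of $Nw$ is such a set and lies in $w+W'$. Hence $W=W^N+W'$.

Let $w\in W^N\cap W'$. The same theorem, applied to $\{f\in W^*\mid \|f\|\leq 1,\ f(w)=\|w\|\}$, gives an $N$-invariant functional $f$ with $f(w)=\|w\|$. It vanishes on $W'$, so $w=0$.
\end{proof}

\subsection{Displaceable normal subgroups}~

\smallskip

A \textit{dual module} is the dual of a module, with the contragredient action. Every reflexive module is a dual module.

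\begin{Thm}[Monod \cite{Mon22}]\label{Thm Monod}
Let $H$ be any group and $H\wr\ZZ=(\bigoplus_{\ZZ}H)\rtimes\ZZ$. Then $\Hb^n(H\wr\ZZ,V)=0$ for all $n\geq 1$ and every separable dual $(H\wr\ZZ)$-module $V$.
\end{Thm}

\begin{Def}
A group $N$ is \textit{displaceable} if for every countable subgroup $H$ there is $t\in N$ such that $H$ commutes with $t^iHt^{-i}$ for all $i\geq 1$.
\end{Def}

\begin{Prop}\label{Prop inflation}
Let $N$ be a displaceable normal subgroup of $E$, and $W$ a reflexive $E$-module. Then the inflation map
\[
\Hb^n(E/N,W^N)\longrightarrow\Hb^n(E,W)
\]
is an isomorphism for all $n\geq 0$.
\end{Prop}

\begin{proof}
We first show that $\Hb^n(N,W)=0$ for $n\geq 1$. Let $c$ be a bounded cocycle and $H$ a countable subgroup of $N$. The inclusion of $H$ extends to a homomorphism $H\wr\ZZ\to N$. The values of the pullback of $c$ span a separable closed submodule of $W$, which is reflexive. By Theorem \ref{Thm Monod} this pullback is a coboundary, and hence so is $c|_H$. Lemma \ref{Lemma countable} shows that $c$ is a coboundary.

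The rest is the usual Hochschild--Serre argument \cite[Section 12]{Mon01}, which we recall. Put $Q=E/N$ and write $\bar g$ for the image of $g$ in $Q$. Let $A^{p,q}$ be the double complex of bounded $E$-equivariant maps $Q^{p+1}\times E^{q+1}\to W$, for $p,q\geq 0$. For fixed $q$, the complex
\[
0\to\Cb^q(E,W)\to A^{0,q}\to A^{1,q}\to\cdots
\]
is exact. A contracting homotopy inserts $\bar g_0$ as the first variable in $Q$, where $g_0$ is the first variable in $E$.

Let $B^q$ be the space of bounded $N$-equivariant maps $E^{q+1}\to W$. Since $E$ is a free $N$-set, the first paragraph shows that $0\to W^N\to B^0\to B^1\to\cdots$ is exact. By the open mapping theorem it remains exact after applying $\ell^\infty(Q^p,\cdot)$. Setting the first variable in $Q$ equal to $1$ identifies the resulting complex with
\[
0\to\Cb^p(Q,W^N)\to A^{p,0}\to A^{p,1}\to\cdots.
\]
Thus $\Hb^n(E,W)$ and $\Hb^n(Q,W^N)$ both map isomorphically to the cohomology of the total complex.

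Finally let $f\in\Cb^n(Q,W^N)$ be a cocycle. Consider the cochains $f(x_0,\ldots,x_p,\bar g_0,\ldots,\bar g_q)$ for $p+q=n-1$. By the cocycle identity they form a zigzag between the images of $f$ and of its inflation. So these two images have the same class up to sign, and inflation is an isomorphism.
\end{proof}

\section{Behaviour of bounded cohomology under approximation}\label{Section approximation}

\subsection{The group of null sequences}~

\smallskip

A \textit{length} on a group $G$ is a function $\ell:G\to\interfo{0}{\infty}$ which is invariant under conjugation and inversion, and satisfies $\ell(1)=0$ and $\ell(gh)\leq\ell(g)+\ell(h)$. It defines a bi-invariant pseudometric. The example to keep in mind is the measure of the support of an interval exchange.

\begin{Def}\label{Def small}
A family $(G_k,\ell_k)$ of groups with lengths has \textit{small displacements} if for every integer $m\geq 1$ there is $\delta_m>0$ with the following property. For every $k$ and every subgroup $H$ of $G_k$ generated by $m$ elements of length at most $\delta_m$, there is $t\in G_k$ such that
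\[
\ell_k(t)\leq 1/m\qquad\text{and}\qquad [H,t^iHt^{-i}]=1\quad\text{for }1\leq i\leq m.
\]
We use the same term for a single group with a length.
\end{Def}

\begin{Nota}\label{Nota sequences}
To a sequence $(G_k,\ell_k)_{k\in\NN}$ we attach its \textit{group of sequences} and its normal subgroup of \textit{null sequences}:
\[
E=\prod_k G_k\Big/\bigoplus_k G_k,\qquad N=\{(g_k)\in E\mid \ell_k(g_k)\to 0\}.
\]
\end{Nota}

\begin{Lem}\label{Lemma null}
If $(G_k,\ell_k)_{k\in\NN}$ has small displacements, then $N$ is displaceable.
\end{Lem}

\begin{proof}
Let $h^{(1)},h^{(2)},\ldots$ be sequences representing the elements of a countable subgroup $H$ of $N$. Choose $k_1<k_2<\cdots$ such that $\ell_k(h^{(j)}_k)\leq\delta_m$ whenever $j\leq m$ and $k\geq k_m$. For $k_m\leq k<k_{m+1}$, let $t_k$ be given by Definition \ref{Def small} for the elements $h^{(1)}_k,\ldots,h^{(m)}_k$. Then $t=(t_k)$ belongs to $N$. For fixed $a,b,i\geq 1$, the elements $h^{(a)}_k$ and $t_k^ih^{(b)}_kt_k^{-i}$ commute for all large $k$. So $H$ commutes with $t^iHt^{-i}$ in $E$.
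\end{proof}

Now suppose that $G_k=G$ for all $k$. Let $\iota:G\to E$ be the diagonal embedding and $\pi:E\to E/N$ the projection. Fix a non-principal ultrafilter $\omega$ on $\NN$.

Let $V$ be a uniformly convex $G$-module. Its ultrapower $V^\omega$ is the space of bounded sequences in $V$, modulo those for which $\lim_\omega\|v_k\|=0$. It is uniformly convex, hence reflexive, and $E$ acts on it coordinatewise. Every $c\in\Cb^n(G,V)$ defines $c^\omega\in\Cb^n(E,V^\omega)$ by
\[
c^\omega(g^{(0)},\ldots,g^{(n)})=\big(c(g^{(0)}_k,\ldots,g^{(n)}_k)\big)_k,
\]
and $c\mapsto c^\omega$ commutes with $d$. Taking weak limits along $\omega$ gives a linear contraction $r:V^\omega\to V$. It is equivariant for the action of $G$ through $\iota$, and
\begin{equation}\label{Eq retract}
r\circ\iota^*c^\omega=c.
\end{equation}

\subsection{Approximation by finite subgroups}~

\begin{Thm}\label{Thm criterion}
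Let $(G,\ell)$ have small displacements. Assume that for every countable subgroup $H$ of $G$ there are finite subgroups $L_k$ of $G$, lengths $\ell_k$ on $L_k$ and maps $\sigma_k:H\to L_k$, for $k\in\NN$, such that:
\begin{enumerate}
\item the family $(L_k,\ell_k)$ has small displacements, and $\ell\leq\ell_k$ on $L_k$;
\item $\ell(\sigma_k(g)^{-1}g)\to 0$ for all $g\in H$;
\item $\ell_k(\sigma_k(gh)^{-1}\sigma_k(g)\sigma_k(h))\to 0$ for all $g,h\in H$.
\end{enumerate}
Then $G$ is UC-acyclic.
\end{Thm}

\begin{proof}
Let $V$ be a uniformly convex $G$-module and $c\in\Cb^n(G,V)$ a cocycle, with $n\geq 1$. Fix a countable subgroup $H$. By Lemma \ref{Lemma countable} and \eqref{Eq retract}, it is enough to show that $\iota^*c^\omega$ is a coboundary on $H$.

Write $V^\omega=U\oplus W'$ as in Lemma \ref{Lemma splitting}, where $U$ is the space of $N$-fixed vectors. Accordingly write $c^\omega=c_1+c_2$. The group $N$ is displaceable by Lemma \ref{Lemma null}, so Proposition \ref{Prop inflation} applies to both summands. Since $W'$ has no nonzero $N$-fixed vector, $c_2$ is a coboundary on $E$. For the other summand we get
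\[
[c_1]=\pi^*\alpha\qquad\text{for some }\alpha\in\Hb^n(E/N,U).
\]

Let $E'$ and $N'$ be the groups attached to $(L_k,\ell_k)$ by Notation \ref{Nota sequences}. We have $E'\subset E$, and $N'\subset N$ by (1). This gives a homomorphism $j:E'/N'\to E/N$. We claim that $j^*\alpha=0$.

By \eqref{Eq average}, the restriction of $c$ to $L_k$ has a primitive $b_k$ of norm at most $\|c\|$. The sequence $(b_k)$ defines a bounded $E'$-equivariant primitive of $c^\omega|_{E'}$. Projecting it to $U$ shows that $[c_1|_{E'}]=0$. But $[c_1|_{E'}]$ is the inflation of $j^*\alpha$ to $E'$. The group $N'$ acts trivially on $U$, and it is displaceable by (1) and Lemma \ref{Lemma null}. So this inflation is injective by Proposition \ref{Prop inflation}, and the claim follows.

By (3), the maps $\sigma_k$ define a homomorphism $\sigma:H\to E'/N'$. By (2) we have $j\circ\sigma=\pi\circ\iota|_H$. Hence
\[
(\iota|_H)^*[c_1]=\sigma^*j^*\alpha=0.
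\]
Thus both $\iota^*c_1$ and $\iota^*c_2$ are coboundaries on $H$.
\end{proof}

\subsection{Dense subgroups}~

\begin{Thm}\label{Thm dense}
Let $G_0$ be a dense subgroup of $(G,\ell)$. If both $(G,\ell)$ and $(G_0,\ell)$ have small displacements, then the restriction $\Hb^n(G,\RR)\to\Hb^n(G_0,\RR)$ is an isomorphism for all $n$.
\end{Thm}

\begin{proof}
Let $E_0$ and $N_0$ be the groups of sequences and of null sequences of $G_0$. The map $E_0/N_0\to E/N$ is injective because $N_0=E_0\cap N$. It is surjective by density. By Lemma \ref{Lemma null} and Proposition \ref{Prop inflation}, the inflations from $E/N$ to $E$ and to $E_0$ are isomorphisms in real bounded cohomology.

For $[c]\in\Hb^n(G_0,\RR)$, let $\alpha(c)$ be the class on $E/N$ whose inflation to $E_0$ is $[c^\omega]$. Put $e[c]=(\pi\iota)^*\alpha(c)\in\Hb^n(G,\RR)$. By \eqref{Eq retract} for $G_0$, the restriction of $e[c]$ to $G_0$ is $[c]$.

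Conversely let $c$ be a bounded cocycle on $G$, and write $[c^\omega]=\pi^*\alpha$. The restriction of $c^\omega$ to $E_0$ is $(c|_{G_0})^\omega$. Hence $\alpha=\alpha(c|_{G_0})$, and $e[c|_{G_0}]=\iota^*[c^\omega]=[c]$. So $e$ is inverse to the restriction.
\end{proof}

\section{A vanishing criterion for full groups}\label{Section full}

Let $Y$ be a Stone space, not necessarily metrizable. Let $G\subset\Homeo(Y)$ be a \textit{full} group: every homeomorphism which locally agrees with elements of $G$ belongs to $G$. Fix a nonempty set $\cM$ of $G$-invariant finitely additive probability measures on the clopen subsets of $Y$. For $A$ clopen and $g\in G$ put
\[
\|A\|=\sup_{\mu\in\cM}\mu(A),\qquad
\ell(g)=\inf\{\|A\|\mid A\text{ is clopen and }g=\Id\text{ outside }A\}.
\]
Then $\ell$ is a length on $G$. We call $\|A\|$ the \textit{size} of $A$.

\subsection{Towers}~

\begin{Def}
A \textit{tower of height $h$} consists of pairwise disjoint nonempty clopen sets $B_1,\ldots,B_h$, called its \textit{levels}, and of elements $g_i\in G$ with $g_i(B_1)=B_i$.

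A permutation $\tau\in\mfS_h$ acts on $B_i$ by $g_{\tau(i)}g_i^{-1}$, and trivially outside the tower. Since $G$ is full, this embeds $\mfS_h$ in $G$, and $\mfA_h$ in $D(G)$. An element $g\in G$ is \textit{compatible} with the level $B_i$ if it agrees on $B_i$ with some element of $\mfS_h$.
\end{Def}

We consider two conditions on $G$.
\begin{itemize}
\item[(D)] For every $h\geq 1$, every nonempty clopen set of size less than $1/h$ is a level of a tower of height $h$.
\item[(T)] For every finite $S\subset G$ and every $0<\eps<1$, there are finitely many disjoint towers of height at least $1/\eps$ with the following properties. The complement of their union has size at most $\eps$. In each tower, each $s\in S$ is compatible with a proportion at least $1-\eps$ of the levels.
\end{itemize}

\begin{Lem}\label{Lemma D}
If $G$ satisfies \textup{(D)} and $D(G)\subset G'\subset G$ is a subgroup, then $(G',\ell)$ has small displacements.
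\end{Lem}

\begin{proof}
Given $m$, choose an odd integer $h>m$ and put $\delta_m=1/(2m^2h)$. Let $H$ be generated by $m$ elements of length at most $\delta_m$. Then $H$ acts trivially outside a clopen set $A$ of size less than $1/(mh)$. If $A$ is empty, take $t=\Id$. Otherwise $A$ is a level of a tower of height $h$. Let $t$ be an $h$-cycle of this tower. It is even, so it belongs to $G'$. We have $\ell(t)\leq h\|A\|\leq 1/m$. For $1\leq i\leq m$ the sets $A$ and $t^i(A)$ are disjoint, so $H$ commutes with $t^iHt^{-i}$.
\end{proof}

Let $L=\prod_j\mfA_{h_j}$ be a finite product of alternating groups. For $\tau=(\tau_j)\in L$, let $\ell_L(\tau)$ be the maximum over $j$ of the proportion of letters moved by $\tau_j$. This is a length on $L$.

\begin{Lem}\label{Lemma alternating}
The family of all pairs $(L,\ell_L)$ has small displacements.
\end{Lem}

\begin{proof}
Take $h$ and $\delta_m$ as in the previous proof. Consider $m$ elements of length at most $\delta_m$. In the $j$-th factor they move a set $A_j$ of at most $h_j/(mh)$ letters. There is therefore a product $t_j$ of $|A_j|$ disjoint $h$-cycles, each of which contains exactly one letter of $A_j$. It is even, it moves a proportion at most $1/m$ of the letters, and $t_j^i(A_j)\cap A_j=\varnothing$ for $1\leq i\leq m$. Take $t=(t_j)$.
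\end{proof}

\begin{Thm}\label{Thm full}
If the full group $G$ satisfies \textup{(D)} and \textup{(T)}, then every subgroup $G'$ of $G$ which contains $D(G)$ is UC-acyclic.
\end{Thm}

\begin{proof}
By Lemma \ref{Lemma D}, the group $G'$ has small displacements. We construct the approximations required by Theorem \ref{Thm criterion}.

Let $S\subset G'$ be finite and $0<\eps<1$. Take towers as in (T), of heights $h_j$. Then $L=\prod_j\mfA_{h_j}$ is a subgroup of $G'$. A measure in $\cM$ gives the same mass to all levels of a given tower, so $\ell\leq\ell_L$ on $L$.

Let $s\in S$. In each tower, $s$ maps the levels with which it is compatible injectively to levels of the same tower. Extend this injection to a permutation, and multiply by a transposition if the result is odd. This defines $\sigma(s)\in L$. In the $j$-th tower it agrees with $s$ on all levels except at most $\eps h_j+2\leq 3\eps h_j$. Taking the complement of the towers into account, we get
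\[
\ell(\sigma(s)^{-1}s)\leq 4\eps.
\]
Suppose that $s$, $s'$ and $ss'$ belong to $S$. Then $\sigma(s)\sigma(s')$ and $\sigma(ss')$ agree on a level $B$ as soon as $\sigma(s')=s'$ on $B$, $\sigma(s)=s$ on $\sigma(s')(B)$, and $\sigma(ss')=ss'$ on $B$. Hence
\[
\ell_L\big(\sigma(ss')^{-1}\sigma(s)\sigma(s')\big)\leq 9\eps.
\]

Now write a countable subgroup $H$ of $G'$ as an increasing union of finite sets $S_k$. Apply this construction to $S_k$ with $\eps_k\to 0$, and put $\sigma_k=1$ outside $S_k$. The two estimates and Lemma \ref{Lemma alternating} give conditions (1)--(3) of Theorem \ref{Thm criterion}.
\end{proof}

\subsection{Almost finite groupoids}~

\smallskip

We follow the conventions of Matui \cite{Mat}. Let $\cG$ be a second countable, Hausdorff, essentially principal \'etale groupoid whose unit space $Y$ is the Cantor set. Its topological full group $G$ consists of the homeomorphisms of $Y$ defined by compact open bisections. A subgroupoid is \textit{elementary} if it is compact, open, principal and contains $Y$. The groupoid $\cG$ is \textit{almost finite} if for every compact $C\subset\cG$ and every $\eps>0$ there is an elementary subgroupoid $\cK$ with
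\begin{equation}\label{Eq almost finite}
|C\cK y\smallsetminus\cK y|<\eps\,|\cK y|\qquad\text{for all }y\in Y.
\end{equation}
Here $\cK y$ is the set of arrows of $\cK$ with source $y$. In this case the set $\cM$ of invariant probability measures is nonempty. Moreover \textit{comparison} holds: if $A$ and $B$ are clopen and $\mu(A)<\mu(B)$ for all $\mu\in\cM$, then some compact open bisection maps $A$ into $B$. See \cite[Section 6, in particular Lemma 6.7]{Mat}.

\begin{Rem}\label{Rem comparison}
Comparison implies (D). Indeed, suppose that $\|A\|<1/h$ and that $i<h$ disjoint copies of $A$ have been found, including $A$ itself. Their complement has measure greater than $1/h$ for every $\mu\in\cM$, so it contains one more copy. An involution in $G$ exchanges this copy with $A$.
\end{Rem}

\begin{proof}[Proof of Theorem \ref{Thm general} (1)]
By Theorem \ref{Thm full} and Remark \ref{Rem comparison}, only (T) remains to be checked. Let $S$ and $\eps$ be given. All orbits are infinite by minimality. By compactness of $Y$ there is thus a compact set $C\subset\cG$ with $|Cy|\geq 2/\eps$ for all $y$. Enlarge $C$ so that it contains the bisections of the elements of $S$, and take $\cK$ satisfying \eqref{Eq almost finite}.

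The compact principal groupoid $\cK$ is given by a partition of $Y$ into finitely many towers: its arrows are the germs of the maps $g_ig_j^{-1}$ between levels. Subdivide the towers so that, for each $s\in S$ and each level, either $s$ is compatible with the level or no arrow of $s$ starting in the level belongs to $\cK$.

Let $y$ lie in a tower of height $h=|\cK y|$. We have $2/\eps\leq|C\cK y|\leq 2h$, so $h\geq 1/\eps$. Each level which is not compatible with $s$ gives an element of $C\cK y\smallsetminus\cK y$: compose the arrow of $\cK$ from $y$ to this level with the arrow of $s$. Distinct levels give distinct elements. So there are fewer than $\eps h$ such levels.
\end{proof}

\section{Bounded cohomology of interval and polytope exchanges}\label{Section IET}

\subsection{Groups of piecewise transformations}~

\smallskip

The following setting contains all the remaining examples.

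\begin{Def}\label{Def system}
A \textit{measured system} consists of:
\begin{enumerate}
\item a standard Borel space $Z$ with a non-atomic $\sigma$-finite measure $\lambda$;
\item a group $\Lambda$ of measure-preserving Borel automorphisms of $Z$, such that every nontrivial element has a null set of fixed points and some countable subgroup is ergodic;
\item a $\Lambda$-invariant ring $\cR$ of Borel sets of finite measure, which is dense among all such sets for the pseudometric $\lambda(A\mathbin{\triangle}B)$;
\item a set $X\in\cR$ with $\lambda(X)=1$.
\end{enumerate}
Its \textit{group} $G$ consists of the bijections of $X$, up to null sets, which agree with an element of $\Lambda$ on each piece of a finite partition of $X$ into sets of $\cR$. Allowing countable Borel partitions defines a larger group $\widehat G$.
\end{Def}

Let $Y$ be the Stone space of the Boolean algebra $\{A\in\cR\mid A\subset X\}$ modulo null sets. By (3) the group $G$ acts faithfully on $Y$, and it is full. In the same way $\widehat G$ is a full group on the Stone space of the measure algebra of $X$. In both cases we take $\cM=\{\lambda\}$. By (2) and (3), the length $\ell(g)$ is the measure of the set of points moved by $g$.

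The group $\widehat G$ always satisfies (D), because by ergodicity any two disjoint Borel subsets of $X$ of the same measure are exchanged by an element of $\widehat G$.

\begin{Exem}\label{Exem Euclidean}
Let $Z=\RR^d$, with Lebesgue measure normalized so that $\lambda(X)=1$.
\begin{enumerate}
\item Let $d=1$, $X=\interfo{0}{1}$ and let $\Gamma$ be dense. Let $\cR$ be generated by the bounded intervals with endpoints in $\tilde\Gamma$. For $\Lambda=\tilde\Gamma$ we get $G=\IET(\Gamma)$. For $\Lambda=\{x\mapsto\pm x+a\mid a\in\tilde\Gamma\}$ we get $G=\IET^{\bowtie}(\Gamma)$. Indeed, if the cut points lie in $\tilde\Gamma$ then so do the lengths of the pieces, and hence the endpoints of their images.
\item Let $\Lambda=\RR^d$, $X=\interfo{0}{1}^d$ and let $\cR$ be generated by the products of bounded intervals. Then $G=\Rec_d$.
\item Let $X=P$ be a $d$-dimensional polytope and let $\cR$ be generated by the polytopes. For $\Lambda=\RR^d$ we get the group of piecewise translations of $P$. For $\Lambda=\Isom(\RR^d)$ we get $\Aut(P)$.
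\end{enumerate}
In each case there are arbitrarily small $\eta>0$ such that $\Lambda$ contains the translations by $\eta\ZZ^d$ and $\cR$ contains the cube $\interfo{0}{\eta}^d$. This gives the density of $\cR$. It also gives a countable dense group of translations in $\Lambda$, which is ergodic.
\end{Exem}

\subsection{Construction of towers}~

\begin{Lem}\label{Lemma grid}
The groups of Example \ref{Exem Euclidean} satisfy \textup{(D)}.
\end{Lem}

\begin{proof}
Let $A\in\cR$ be a subset of $X$ with $0<\lambda(A)<1/h$. Consider the grid of cubes of side $\eta$. Let $a$ be the number of cubes which meet $A$, and $b$ the number of cubes contained in $X$. Both $A$ and $X$ have null boundary, so $b\geq ha$ when $\eta$ is small. Hence $X$ contains $h-1$ disjoint families of $a$ cubes, all disjoint from $A$. Translating the pieces of $A$ into each family gives $h-1$ disjoint copies of $A$. Each of them is exchanged with $A$ by an involution in $G$.
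\end{proof}

We use the theorem of Ornstein--Weiss and Connes--Feldman--Weiss \cite{CFW} in the following form. Let a countable amenable group act on a standard $\sigma$-finite measure space, preserving the measure. Then, off a null set, its orbit relation is an increasing union of Borel equivalence relations with finite classes.

\begin{Prop}\label{Prop T}
In a measured system with $\Lambda$ amenable, both $G$ and $\widehat G$ satisfy \textup{(T)}.
\end{Prop}

\begin{proof}
Let $S\subset\widehat G$ be finite and $0<\eps<1$. Choose a countable partition $\cP$ of $X$ and a countable ergodic subgroup $\Lambda_0$ of $\Lambda$ such that each $s\in S$ agrees with an element of $\Lambda_0$ on each piece of $\cP$. If $S\subset G$, we take $\cP$ finite, with pieces in $\cR$. After removing a null set, $\Lambda_0$ acts freely.

The restriction to $X$ of the orbit relation of $\Lambda_0$ has infinite classes, since it is ergodic and $\lambda$ has no atoms. It is an increasing union of Borel relations with finite classes. For such a relation $K$, call $x\in X$ \textit{exceptional} if its class $K(x)$ has fewer than $1/\eps$ points, or if $s(x)\notin K(x)$ for some $s\in S$. Choose $K$ so that the exceptional points have measure less than $\eps^2/2$. Discard the classes in which their proportion exceeds $\eps$. Since $K$ preserves the measure, the discarded set has measure less than $\eps/2$. Every remaining class contains a non-exceptional point, so it has at least $1/\eps$ points.

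Choose a Borel transversal for the remaining classes. To a point $x$ of the transversal attach the finite set $T=\{\gamma\in\Lambda_0\mid\gamma x\in K(x)\}$ and, for each $\gamma\in T$, the piece of $\cP$ which contains $\gamma x$. These data take countably many values. So we obtain finitely many Borel sets $B_j$ of positive measure, finite sets $T_j\subset\Lambda_0$ containing $1$, and pieces $P_{j,\gamma}\in\cP$ such that:
\begin{itemize}
\item the sets $\gamma B_j$, for all $j$ and $\gamma\in T_j$, are pairwise disjoint, and their union has measure greater than $1-\eps$;
\item $\gamma B_j\subset P_{j,\gamma}$.
\end{itemize}
For each $j$, the sets $\gamma B_j$ are the levels of a tower. Its maps are the involutions which exchange $B_j$ and $\gamma B_j$ by $\gamma^{\pm 1}$.

Let $s\in S$ agree with $\theta\in\Lambda_0$ on $P_{j,\gamma}$. If $\theta\gamma\in T_j$, then $s$ is compatible with $\gamma B_j$. This condition holds as soon as $\gamma x$ is non-exceptional for some $x\in B_j$, and hence for a proportion at least $1-\eps$ of the $\gamma\in T_j$. This proves (T) for $\widehat G$.

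For $G$ the levels must lie in $\cR$. Choose $B_j'\in\cR$ close to $B_j$ in measure, and put
\[
B_j''=B_j'\cap\bigcap_{\gamma\in T_j}\gamma^{-1}\Big(P_{j,\gamma}\smallsetminus\bigcup_{(i,\gamma')\neq(j,\gamma)}\gamma'B_i'\Big),
\]
where $\gamma'$ ranges over $T_i$. Then $B_j''\in\cR$, the sets $\gamma B_j''$ are pairwise disjoint, and $\gamma B_j''\subset P_{j,\gamma}$. The same finite formula, applied to the sets $B_i$ instead of the $B_i'$, returns $B_j$. So $B_j''$ tends to $B_j$ in measure as all the $B_i'$ tend to the $B_i$. For close enough approximations, the new towers still cover a set of measure greater than $1-\eps$. The compatibility condition above involves only $T_j$ and the pieces $P_{j,\gamma}$, so it still holds.
\end{proof}

\subsection{The vanishing theorems}~

\begin{proof}[Proof of Theorem \ref{Thm IET}, of Theorem \ref{Thm general} (2) and (3), and of Theorem \ref{Thm scissors} for $d\leq 2$]
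If $\Gamma$ is finite, the groups of Theorem \ref{Thm IET} are finite and \eqref{Eq average} applies. Otherwise $\Gamma$ is dense. The groups $\IET(\Gamma)$ and $\IET^{\bowtie}(\Gamma)$, the groups of Theorem \ref{Thm general} (2), and $\Aut(P)$ for $d\leq 2$ all appear in Example \ref{Exem Euclidean} with $\Lambda$ solvable. They satisfy (D) by Lemma \ref{Lemma grid} and (T) by Proposition \ref{Prop T}. The group of Theorem \ref{Thm general} (3) is the group $\widehat G$ of a measured system with $\Lambda=\ZZ$, so it satisfies (D) and (T) as well. We conclude by Theorem \ref{Thm full}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Coro quasi}]
The coboundary of a quasimorphism $f$ is a bounded $2$-cocycle. By Theorem \ref{Thm IET} it is also the coboundary of a bounded function $b$, so $f-b$ is a homomorphism to $\RR$. The first two statements now follow from Lacourte's theorem. The stable commutator length vanishes by Bavard duality \cite{Bav}. Finally, by the Hahn--Banach theorem, a homology class of positive $\ell^1$-seminorm pairs nontrivially with some bounded cohomology class. In positive degree there is no such class.
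\end{proof}

\section{The non-amenable case}\label{Section nonamenable}

In this section we consider a measured system in which $\Lambda$ is arbitrary.

\subsection{Passing to measurable pieces}~

\begin{Prop}\label{Prop hat}
If $G$ satisfies \textup{(D)}, then the restriction $\Hb^n(\widehat G,\RR)\to\Hb^n(G,\RR)$ is an isomorphism for all $n$.
\end{Prop}

\begin{proof}
Both groups have small displacements by Lemma \ref{Lemma D}. By Theorem \ref{Thm dense} it is enough to show that $G$ is dense in $\widehat G$. The closure of $G$ is a subgroup, since the pseudometric is bi-invariant.

By Rokhlin's lemma, every element of $\widehat G$ is a limit of elements of $\widehat G$ with finite orbits. Each of these is a product of two involutions of $\widehat G$, obtained by writing each cycle as a product of two reflections. An involution is a limit of finite products of elements $\tau(\gamma,A)$. Here $\gamma\in\Lambda$, the sets $A$ and $\gamma A$ are disjoint Borel subsets of $X$, and $\tau(\gamma,A)$ exchanges them by $\gamma^{\pm 1}$.

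It remains to approximate $\tau(\gamma,A)$. Choose $A'\in\cR$ close to $A$, and put
\[
A''=(A'\cap X\cap\gamma^{-1}X)\smallsetminus\gamma^{-1}A'.
\]
This set belongs to $\cR$ and is close to $A$. Moreover $A''$ and $\gamma A''$ are disjoint subsets of $X$. So $\tau(\gamma,A'')$ belongs to $G$ and is close to $\tau(\gamma,A)$.
\end{proof}

The next proof uses the familiar averaging of a cocycle over an invariant measure; see for instance \cite{BM}. Proposition \ref{Prop hat} allows us to test the averaged class on a subgroup of $\widehat G$ which need not be contained in $G$.

\begin{Prop}\label{Prop transfer}
Assume that $G$ satisfies \textup{(D)}, and let $n\geq 1$. Let $\Delta$ be a subgroup of $\Lambda$ which preserves a Borel set $B\subset X$ of positive measure. There is a linear map $\Hb^n(\Lambda,\RR)\to\Hb^n(G,\RR)$ which does not vanish on any class whose restriction to $\Delta$ is nonzero.
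\end{Prop}

\begin{proof}
For $g\in\widehat G$ and almost every $x\in X$, let $u(g,x)\in\Lambda$ be the element by which $g$ acts on the piece containing $g^{-1}x$. By Definition \ref{Def system} (2) it is well defined almost everywhere. It takes countably many values for fixed $g$, and $u(gh,x)=u(g,x)\,u(h,g^{-1}x)$. For $c\in\Cb^n(\Lambda,\RR)$ put
\[
Ic(g_0,\ldots,g_n)=\int_X c\big(u(g_0,x),\ldots,u(g_n,x)\big)\,d\lambda(x).
\]
The cochain $Ic$ is bounded. It is $\widehat G$-invariant by the invariance of $c$ and of $\lambda$, and $I$ commutes with $d$.

Map $\Delta$ to $\widehat G$ by letting it act on $B$ as given, and trivially on $X\smallsetminus B$. If $c$ is a cocycle, the pullback of $Ic$ to $\Delta$ is the sum of $\lambda(B)\,c|_\Delta$ and of a constant cocycle. The latter is a coboundary, since it comes from the trivial group. So $[Ic]\neq 0$ whenever $[c|_\Delta]\neq 0$. By Proposition \ref{Prop hat}, the restriction of $[Ic]$ to $G$ is then nonzero too.
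\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm measurable}]
Let $Z=X$ be the Cantor set, $\cR$ its algebra of clopen sets and $\lambda$ the invariant measure. This measure is ergodic by uniqueness. By minimality it has full support and no atoms. We thus have a measured system, whose groups $G$ and $\widehat G$ are the topological and the measurable full group. Condition (D) holds by Remark \ref{Rem comparison}. Apply Proposition \ref{Prop hat}, and Proposition \ref{Prop transfer} with $\Delta=\Lambda$ and $B=X$. In degree $0$ all three spaces are $\RR$.
\end{proof}

\subsection{Piecewise isometries in dimension at least three}~

\smallskip

We need the boundedness of the Borel class of degree $3$.

\begin{Thm}[Bucher--Burger--Iozzi \cite{BBI}]\label{Thm BBI}
There are classes $\beta_d\in\Hb^3(\PSL_d(\CC),\RR)$, for $d\geq 2$, with the following properties. The class $\beta_2$ is the hyperbolic volume class. For $d\geq 3$, the classes $\beta_d$ and $\beta_{d-1}$ have the same pullback to $\SL_{d-1}(\CC)$, embedded as a corner. The pullback of $\beta_d$ by the irreducible representation of $\PSL_2(\CC)$ is $\frac{d(d^2-1)}{6}\beta_2$.
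\end{Thm}

To obtain a nonzero class on a compact rotation group, we use the classical device of twisting by a field automorphism.

\begin{proof}[Proof of Theorem \ref{Thm scissors} for $d\geq 3$]
Let $\rho$ be a field automorphism of $\CC$ which sends $\sqrt[3]{2}$ to a non-real cube root of $2$. Let $\Lambda=\Isom(\RR^d)$. Taking linear parts and applying $\rho$ to the matrix entries gives a homomorphism
\[
\Lambda\longrightarrow\PGL_d(\CC)=\PSL_d(\CC).
\]
Let $\beta\in\Hb^3(\Lambda,\RR)$ be the pullback of $\beta_d$.

The field $\QQ(\sqrt[3]{2})$ has one real place and one complex place, and the form $x^2+y^2+z^2$ is definite at the real place. By the theorem of Borel and Harish-Chandra \cite{BHC}, the map $\rho$ therefore embeds $\SO_3(\ZZ[\sqrt[3]{2}])$ as a cocompact lattice in $\SO_3(\CC)\simeq\PSL_2(\CC)$. Let $\Delta\subset\SO_3(\RR)$ be a torsion-free subgroup of finite index in $\SO_3(\ZZ[\sqrt[3]{2}])$. Then $\rho(\Delta)$ is the fundamental group of a closed oriented hyperbolic $3$-manifold $M$.

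Place the origin at the centre of a ball $B\subset P$, and let $\Delta$ act on the first three coordinates. It preserves $B$. The standard representation of $\SO_3(\CC)$ is the irreducible $3$-dimensional representation of $\PSL_2(\CC)$. So, by Theorem \ref{Thm BBI}, the class $\beta|_\Delta$ takes the value $\pm 4\operatorname{vol}(M)\neq 0$ on the fundamental class of $M$. The group $\Aut(P)$ satisfies (D) by Lemma \ref{Lemma grid}, and Proposition \ref{Prop transfer} gives $\Hb^3(\Aut(P),\RR)\neq 0$.
\end{proof}

\end{document}
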